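\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Rm}{{\rm Rm}}
\newcommand{\We}{\mathcal{W}}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\fmin}{f_{\min}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}

\begin{document}

\title[Ricci solitons with a round end]{On the uniqueness problem for Ricci solitons with a round end}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Bryant soliton is the only complete steady gradient Ricci soliton of dimension $n\geq4$ that is asymptotic to the round cylinder. We also prove that Bryant's expanders are the only complete expanding gradient Ricci solitons of dimension $n\geq 3$ that are asymptotic to a cone over a round sphere, whatever its radius. Nothing is assumed on the curvature or the topology of the interior. This removes the positivity hypotheses from theorems of Brendle and Chodosh, and it identifies the four-dimensional steady singularity models with tangent flow $\Sph^3\times\R$ at infinity. The proof adapts a comparison algorithm devised by Agostiniani, Borghini and Mazzieri for the Serrin problem on ring-shaped domains. The end of the soliton selects a model solution, a sharp gradient estimate holds with respect to that model, and the estimate turns out to be exactly the curvature hypothesis of the Positive Mass Theorem for a conformally related metric of zero mass.
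\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

The objects of this paper are {\em gradient Ricci solitons} $(M,g,f)$. Here $(M,g)$ is a complete, connected, noncompact Riemannian manifold of dimension $n=m+1\geq3$, and the smooth function $f$ solves
\begin{equation}\label{eq:sol}
\na^2f\,=\,\Ric+\frac{\ep}{2}\,g\,,\qquad \ep\in\{0,1\}\,.
\end{equation}
The soliton is {\em steady} if $\ep=0$ and {\em expanding} if $\ep=1$. Steady solitons model slowly forming singularities of the Ricci flow, while expanding ones describe how the flow can emerge from a conical singularity. We write $R$ for the scalar curvature and $W=|\na f|^2$. By Hamilton's identity, $R+W-\ep f$ is constant. After rescaling the metric (if $\ep=0$ and $R$ is positive somewhere) or adding a constant to $f$ (if $\ep=1$), we can and will assume that
\begin{equation}\label{eq:norm}
\Delta f+W\,=\,R+W+\frac{\ep n}2\,=\,F(f)\,,\qquad\hbox{where}\quad
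F(t)=\begin{cases}1&\hbox{if }\ep=0,\\ t&\hbox{if }\ep=1.\end{cases}
\end{equation}

The rotationally symmetric solitons on $\R^n$ were found by Bryant~\cite{Bry}, see also~\cite[Chapter~1]{Chow}. We call them {\em model solutions} and label them by the minimum $b$ of their potential. Away from the origin they read
\begin{equation}\label{eq:model}
g_b\,=\,\frac{dt^2}{W_b(t)}+r_b(t)^2\,g_{\Sph^m}\,,\qquad f=t\in(b,+\infty)\,,
\end{equation}
where $W_b$ and $r_b$ are positive for $t>b$ and vanish at $t=b$. If $\ep=0$, then $b\in\R$, $W_b(t)=W_0(t-b)$, and all the $g_b$'s are isometric to the {\em Bryant soliton}, which has positive sectional curvature and opens like a paraboloid. If $\ep=1$, then $b>0$, and the {\em Bryant expander} $g_b$ opens like a cone. The following definition describes these two behaviours.

\begin{definition}[Round end]\label{def:round}
A soliton has a {\em round end} in either of the following cases.
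\begin{itemize}
\item[(i)] $\ep=0$, $n\geq4$, $R>0$ outside a compact set and, for every sequence $p_j\to\infty$, the manifolds $(M,R(p_j)g,p_j)$ converge in the smooth Cheeger--Gromov sense to the round cylinder $\R\times\Sph^m$ of scalar curvature $1$. We then say that the soliton is {\em asymptotically cylindrical}.
\item[(ii)] $\ep=1$, $n\geq3$, and the complement of a compact set can be identified with $(s_0,+\infty)\times\Sph^m$ so that, for some $c>0$, the metric $g^c=ds^2+c^2s^2g_{\Sph^m}$ satisfies $|\na_{g^c}^k(g-g^c)|_{g^c}=o(s^{-k})$ as $s\to+\infty$, for every $k\geq0$. We then say that the soliton is {\em asymptotic to the round cone of aperture $c$}.
\end{itemize}
\end{definition}

In these dimensions the model solutions have a round end, and we denote by $c_b$ the aperture of the expander $g_b$. The problem is whether any other soliton has a round end.

\subsection{Steady solitons.}
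After settling Perelman's conjecture on three-dimensional steady solitons in~\cite{Bre13}, Brendle proved the following result.

\begin{theorem}[\cite{Bre14}]
An asymptotically cylindrical steady gradient Ricci soliton of dimension $n\geq4$ with positive sectional curvature is rotationally symmetric.
\end{theorem}

\noindent
His notion of asymptotically cylindrical also includes the linear decay of $R$, which we shall deduce in Lemma~\ref{le:levels}. His proof extends the Killing fields of the cylinder to the interior, through a Liouville theorem for the Lichnerowicz equation that depends on the sign of the curvature. Zhao and Zhu~\cite{ZZ} replaced positivity with a weaker pinching condition, and Law~\cite{Law} reached the conclusion under a quantitative rigidity condition on the soliton. (An early version of~\cite{Law} announced the statement without additional conditions. As far as we know, that claim was not maintained.) Hypotheses of this kind are a serious restriction, because for $n\geq4$ the curvature of a singularity model need not have a sign. Our first result dispenses with them.

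\begin{thmx}\label{thm:A}
An asymptotically cylindrical steady gradient Ricci soliton of dimension $n\geq4$ is isometric, up to scaling, to the Bryant soliton.
\end{thmx}

Consider a four-dimensional steady soliton that arises as a finite time singularity model of a compact Ricci flow, and whose tangent flow at infinity is $\Sph^3\times\R$. Bamler, Chow, Deng, Ma and Zhang~\cite{BCDMZ} proved that, for every $\delta>0$, all its points outside a compact set are centres of $\delta$-necks. This is condition (i) of Definition~\ref{def:round}, so we obtain the following.

\begin{corollary}
The Bryant soliton is, up to scaling, the only four-dimensional steady gradient soliton singularity model whose tangent flow at infinity is $\Sph^3\times\R$.
\end{corollary}

\subsection{Expanding solitons.}
Chodosh~\cite{Cho} carried Brendle's method over to expanders, proving that those with positive sectional curvature that are asymptotic to a round cone are rotationally symmetric. Deruelle~\cite{Der} proved existence and uniqueness for more general cones within the class of positive curvature operator, and~\cite{Law} contains a conditional result for expanders as well. When $c>1$ the cone has negative scalar curvature, so that positivity assumptions cannot hold. Our second result covers every aperture.

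\begin{thmx}\label{thm:B}
An expanding gradient Ricci soliton of dimension $n\geq3$ that is asymptotic to a round cone is isometric to a Bryant expander. Two such solitons with the same aperture are isometric.
\end{thmx}

To the best of our knowledge, which may not extend to the most recent preprints, both theorems are new in this generality.

\subsection{Comparison with the model solutions.}
We do not construct Killing fields. We follow instead the algorithm that Agostiniani, Borghini and Mazzieri~\cite{ABM} developed for the torsion function of a ring-shaped domain. They use the slope of the solution at the boundary to single out a radial model, through a parameter called the expected core radius. They then bound the gradient of the solution by that of the model on corresponding level sets, and deduce sharp length bounds. In our setting the boundary is at infinity, and the parameter to be read from it is the minimum of the potential.

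\begin{definition}[Expected minimum]\label{def:exp}
Let $(M,g,f)$ be a soliton with a round end. Its {\em expected minimum} $b_\infty$ is defined as follows.
\begin{itemize}
\item[(i)] If $\ep=0$, it is the real number for which $W=W_{b_\infty}(f)+O(e^{-\theta f})$ at infinity, for some $\theta>0$.
\item[(ii)] If $\ep=1$, it is $\inf\{b>0: c_b=c\}$, with the convention $\inf\emptyset=+\infty$.
\end{itemize}
\end{definition}

\begin{thmx}\label{thm:C}
Let $(M,g,f)$ be a soliton with a round end. Then $f$ attains its minimum $\fmin$, the expected minimum is well defined, and
$$
b_\infty\,\leq\,\fmin\,.
$$
If equality holds, then $(M,g)$ is isometric to the model solution $g_{b_\infty}$.
\end{thmx}

Theorems~\ref{thm:A} and~\ref{thm:B} are obtained by excluding the strict inequality. The model $g_{b_\infty}$ becomes Euclidean when it is multiplied by a suitable function of the potential. We multiply $g$ by the same function of $f$. The new metric is asymptotically flat with zero mass, and its scalar curvature is a {\em positive} multiple of $W_{b_\infty}(f)-W$. The gradient estimate thus allows us to apply the Positive Mass Theorem.

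\subsection{Comments and further directions.}
Gradient comparisons with a reference solution originate in the theory of static spacetimes, see~\cite{BS,CS,BM}. The conformal use of the Positive Mass Theorem is due to Bunting and Masood-ul-Alam~\cite{BMA}, and the two tools were combined in the study of static stars~\cite{BS,LM}. The analogy between solitons and static metrics was already exploited by Brendle~\cite{Bre11}, who built a Robinson-type identity from the Bryant soliton. The relation between the Cotton tensor and the level sets of $f$ that we use in Lemma~\ref{le:weyl} comes from Cao and Chen~\cite{CC}. When the model is flat, our gradient estimate reads $R\geq0$ and no conformal change is needed. For earlier results on the sign of $R$ and on the rigidity of expanders with fast curvature decay, see~\cite{Chan}.

The sphere cannot be replaced by an arbitrary space form. Appleton~\cite{App} constructed steady solitons asymptotic to $\R\times\Sph^3/\mathbb{Z}_k$ on the line bundles $\mathcal{O}(-k)$ over $\mathbb{CP}^1$, for $k\geq3$. These are precisely the bundles carrying LeBrun's asymptotically locally Euclidean metrics of negative mass~\cite{LeB}, which agrees with the role played by the mass in our proof. We do not address the uniqueness of Appleton's solitons, nor that of non-gradient expanders.

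\subsection{Plan of the paper.}
In Section~\ref{sec:end} we show that the expected minimum is well defined and that the soliton agrees with the corresponding model to infinite order at infinity. Section~\ref{sec:grad} contains the gradient estimate. Theorem~\ref{thm:C} is proved in Section~\ref{sec:C}, and Theorems~\ref{thm:A} and~\ref{thm:B} in Section~\ref{sec:AB}. The Appendix, which only uses the notation of equation~\eqref{eq:ODE}, deals with radial expanders.

\section{The expected minimum of a round end}\label{sec:end}

Let $L=\Delta+\langle\na f,\na\,\cdot\,\rangle$, so that $Lf=F(f)$. We shall use the standard identities
\begin{equation}\label{eq:ham}
\na R=-2\,\Ric(\na f)\,,\qquad LR=-2|\Ric|^2-\ep R\,,\qquad LW=2|\na^2f|^2+\ep W\,.
\end{equation}
Set $\Sigma_t=\{f=t\}$ and, where $W>0$, set $\nu=\na f/\sqrt W$ and $Y=\na f/W$. Let $Z$ be the component of $\Ric$, or equivalently of $\na^2f$, orthogonal to $g$ and $\nu\otimes\nu$. Let $T$ be the restriction of $Z$ to the level sets, which is trace-free. Since $\na^2f(\nu,\nu)=YW/2$ and $\Delta f=F-W$, the last identity in~\eqref{eq:ham} becomes
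\begin{equation}\label{eq:LW}
\begin{gathered}
LW\,=\,Q(f,W,YW)+2|Z|^2\,,\\
Q(t,x,p)\,:=\,\frac{p^2}2+\frac2m\Big(F(t)-x-\frac p2\Big)^2+\ep x\,.
\end{gathered}
\end{equation}
In particular, every $W_b$ solves
\begin{equation}\label{eq:ODE}
V\,V''+F\,V'\,=\,Q(t,V,V')\,.
\end{equation}
If $f$ is proper and has no critical points in $\{f>t_0\}$, the flow of $Y$ identifies this set with a product $(t_0,+\infty)\times\Sigma$, on which $f=t$ and
\begin{equation}\label{eq:flow}
g=\frac{dt^2}W+\gamma_t\,,\qquad
\pa_t\gamma_t=\frac2W\,\na^2f_{|\Sigma_t}=\frac{2}{mW}\Big(F-W-\frac{YW}2\Big)\gamma_t+\frac2W\,T\,.
\end{equation}

From now on, $(M,g,f)$ is a soliton with a round end. The symbols $o$ and $O$ refer to the limit at infinity, and the positive constants $C$ and $\theta$ may change from line to line.

\begin{lemma}\label{le:levels}
The function $f$ tends to $+\infty$ at infinity. For large $t$, the level set $\Sigma_t$ is regular and diffeomorphic to $\Sph^m$. Moreover:
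\begin{itemize}
\item[(i)] If $\ep=0$, then $R>0$ on $M$, the sectional curvatures of $\Sigma_t$ are $(1+o(1))/(2(m-1)t)$, and
\begin{equation}\label{eq:Rsteady}
R=\frac{m+o(1)}{2f}\,,\qquad YR=-\Big(\frac2m+o(1)\Big)R^2\,.
\end{equation}
\item[(ii)] If $\ep=1$, then $f>0$ on $M$, the sectional curvatures of $\Sigma_t$ are $(1+o(1))/(4c^2t)$, and
\begin{equation}\label{eq:Wexp}
W=f-\frac n2-\frac{\Lambda_M-m(m-1)/4+o(1)}{f}\,,\qquad \Lambda_M:=\frac{m(m-1)}{4c^2}\,.
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
(i) As $LR\leq0$ and $R>0$ outside a compact set, the Minimum Principle gives $R>0$, hence $W<1$. The convergence to the cylinder gives $|\na R|=o(R^{3/2})$, $\Delta R=o(R^2)$ and $|\Ric|^2=(1/m+o(1))R^2$. By~\eqref{eq:ham},
$$
\langle\na f,\na R\rangle=-(2/m+o(1))R^2\,.
$$
The left hand side is $o(R^{3/2})$. Hence $R\to0$, $W\to1$, and the second formula in~\eqref{eq:Rsteady} holds. Given a small $\delta>0$, choose a compact set $K$ outside which $W>1/2$ and $|Y(1/R)-2/m|<\delta$. Since $1/R$ is positive, the backward integral curve of $Y$ from any $p\notin K$ reaches $K$, say at $q$. As $Yf=1$, the ratio of $1/R(p)-1/R(q)$ to $f(p)-f(q)$ differs from $2/m$ by at most $\delta$. It follows that $f\to+\infty$ and $fR\to m/2$.

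A complete steady soliton that is not Ricci flat has only one end~\cite{MW}, so $\Sigma_t$ is connected for large $t$. Since $|\Ric(\nu)|=|\na R|/(2\sqrt W)=o(R)$, the normal $\nu$ approaches the axis of the limit cylinders. The second fundamental form of $\Sigma_t$ is $O(R)$, so by the Gauss equation its sectional curvatures are $(1+o(1))R/(m(m-1))$, as claimed. By Myers' Theorem its diameter is $O(R^{-1/2})$. Thus $\Sigma_t$ lies in a single almost cylindrical region and is transverse to the axial lines. Its projection to $\Sph^m$ is then a covering map, hence a diffeomorphism.

(ii) The field $X=\na f-(s/2)\pa_s$ satisfies $|\na X|=o(1)$, by~\eqref{eq:sol}. Integrating along the rays, we get $|X|=o(s)$. Therefore $f=(1+o(1))s^2/4$, $\nu=\pa_s+o(1)$, and the far level sets are radial graphs with principal curvatures $(1+o(1))/s$. The ambient curvature of their tangent planes is $(c^{-2}-1+o(1))/s^2$, and $R=m(m-1)(c^{-2}-1+o(1))/s^2$. The Gauss equation and~\eqref{eq:norm} give the two expansions. At a minimum point we have $f=\Delta f\geq0$, and the Strong Maximum Principle for $Lf=f$ gives $f>0$.
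\end{proof}

\subsection{Exponential decay on a cylindrical end.}
In this subsection $\ep=0$. By Definition~\ref{def:round} and Lemma~\ref{le:levels}, the injectivity radius is bounded below, and $\Rm$, $\nu$, $Y$ are bounded near infinity together with each of their covariant derivatives. We call a tensor {\em negligible} if, for some $\theta>0$, it is $O(e^{-\theta f})$ together with each of its covariant derivatives. By interpolation on balls of fixed radius, a tensor that is $O(e^{-\theta f})$ and has bounded derivatives of every order is negligible.

\begin{lemma}\label{le:weyl}
The Weyl tensor $\We$, the tensor $Z$ and the tangential gradient $\na^\top R$ of $R$ along the level sets are negligible.
\end{lemma}

\begin{proof}
Since $n\geq4$, the Cotton tensor is a constant multiple of ${\rm div}\,\We$, hence it is $O(|\na\We|)$. By~\eqref{eq:sol} and the Ricci identity, it equals
$$
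R_{ijkl}\na_lf-\frac1{2m}\big(\na_iR\,g_{jk}-\na_jR\,g_{ik}\big)\,,
$$
with the convention that $R_{1212}$ is a sectional curvature. Evaluating on $(e,\nu,\nu)$, with $e\perp\nu$, we find $|\na^\top R|\leq C|\na\We|$. By~\eqref{eq:ham}, the same bound holds for $Z(\nu,\cdot)$. Evaluating on $(\nu,e,e')$, with $e,e'\perp\nu$, we find that the trace-free part of $\Rm(\nu,\cdot,\nu,\cdot)$ on $\nu^\perp$ is $O(|\na\We|)$. This part equals $E+T/(m-1)$, where $E=\We(\nu,\cdot,\nu,\cdot)$. Therefore
\begin{equation}\label{eq:TE}
T=-(m-1)E+O(|\na\We|)\,,\qquad |Z|+|\na^\top R|\leq C\big(|\We|+|\na\We|\big)\,,
\end{equation}
and it is enough to prove that $|\We|$ decays exponentially.

The evolution equation of the Weyl tensor under the Ricci flow~\cite{CM} gives, on a steady soliton,
$$
L|\We|^2\,=\,2|\na\We|^2-\frac8{m-1}\,\We_{ijkl}R_{ik}R_{jl}+O(|\We|^3)\,.
$$
Write $\Ric=\alpha g+\mu\,\nu\otimes\nu+Z$. The convergence to the cylinder gives $\mu=-(1+o(1))R/m$ and $|Z|+|\We|=o(R)$. Using~\eqref{eq:TE}, we obtain
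\begin{align*}
\We_{ijkl}R_{ik}R_{jl}&=2\mu\langle E,T\rangle+O(|\We||Z|^2)\\
&=\frac{2(m-1)}m\,R\,|E|^2+O(R)|\We||\na\We|+o(R)|\We|^2\,.
\end{align*}
The restriction of $\We$ to $\nu^\perp$ is an algebraic curvature tensor in dimension $m\geq3$, with trace-free Ricci tensor $-E$. Its squared norm is thus at least $4|E|^2/(m-2)$. The components of $\We$ with two normal indices contribute a further $4|E|^2$, so that $|\We|^2\geq4(m-1)|E|^2/(m-2)$. Absorbing the mixed term into $2|\na\We|^2$, at the cost of $O(R^2)|\We|^2$, we arrive at
$$
L|\We|^2\,\geq\,-\Big(\frac4m\cdot\frac{m-2}{m-1}+o(1)\Big)R\,|\We|^2\,.
$$
On the other hand,
$$
L(R^2)=-\Big(\frac4m+o(1)\Big)R^3\,,\qquad Le^{-f/2}=\Big(\frac W4-\frac12\Big)e^{-f/2}\leq-\frac14\,e^{-f/2}\,.
$$
Fix $\beta$ with $\frac4m\frac{m-2}{m-1}<\beta<\frac4m$. If $t_0$ is large, then on $\{f\geq t_0\}$ the operator $L+\beta R$ is nonnegative on $|\We|^2$ and negative on both $R^2$ and $e^{-f/2}$. Choose $C>0$ so that $\varphi=|\We|^2-Ce^{-f/2}$ is negative on $\Sigma_{t_0}$. If $\varphi$ were positive somewhere in $\{f\geq t_0\}$, then $\varphi/R^2$ would attain an interior maximum $a>0$, because $|\We|=o(R)$. At that point $\varphi-aR^2$ would have a maximum equal to zero, while $(L+\beta R)(\varphi-aR^2)>0$. This is impossible, so $|\We|^2\leq Ce^{-f/2}$.
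\end{proof}

\begin{lemma}\label{le:binf}
There is a unique $b_\infty\in\R$ as in Definition~\ref{def:exp}, and $W-W_{b_\infty}(f)$ is negligible.
\end{lemma}

\begin{proof}
Uniqueness holds because $W_0'(t)=(m+o(1))/(2t^2)$, by~\eqref{eq:Rsteady} applied to the Bryant soliton. For existence, let $u(t)$ be the value of $R$ at the point where a fixed integral curve of $Y$ meets $\Sigma_t$. From $\na R=(YR)\na f+\na^\top R$ we get $LR=W\,YYR+YR+{\rm div}\na^\top R$. As $W=1-R$, formula~\eqref{eq:LW} and Lemma~\ref{le:weyl} give
$$
(1-u)\,u''+u'+\frac{(u')^2}2+\frac2m\Big(u+\frac{u'}2\Big)^2=O(e^{-\theta t})\,.
$$
By~\eqref{eq:Rsteady}, we may regard $t$ and $v=-u'$ as functions of small $u>0$, with $t=(m+o(1))/(2u)$ and $v=(2/m+o(1))u^2$. The equation becomes
$$
\frac{dv}{du}=G(u,v)+O(e^{-\theta/u})\,,\qquad G(u,v)=\frac1{1-u}\Big[1-\frac v2-\frac{2}{mv}\Big(u-\frac v2\Big)^2\Big].
$$
The corresponding functions $\bar t(u)$, $\bar v(u)$ of the model $g_0$ have the same asymptotics and solve the same equation without error term. Between $v$ and $\bar v$ we have $\pa_vG=(m/2+o(1))u^{-2}\geq u^{-2}$. In the variable $x=1/u$, this gives
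$$
\frac{d}{dx}(v-\bar v)=-a(x)\,(v-\bar v)+O(e^{-\theta x})\,,\qquad a(x)\geq1\,,
$$
whence $v-\bar v=O(e^{-\theta/u})$. Since $d(t-\bar t\,)/du=1/\bar v-1/v$, there is a constant $b_\infty$ with $t-\bar t=b_\infty+O(e^{-\theta/u})$. In other words, $1-u(t)=W_0(t-b_\infty)+O(e^{-\theta t})$. The oscillation of $R$ on $\Sigma_t$ is exponentially small, by Lemma~\ref{le:weyl} and the diameter bound, so $W-W_{b_\infty}(f)=O(e^{-\theta f})$. Finally, all the derivatives of $W_0$ are bounded at infinity, being the functions $Y^kW$ of the Bryant soliton. Interpolation concludes the proof.
\end{proof}

\subsection{Agreement with the model at infinity.}
We return to $\ep\in\{0,1\}$. If $\ep=1$, Lemma~\ref{le:bryant} shows that $c_b$ is continuous and diverges as $b\to0$. Hence $b_\infty>0$, and $c_{b_\infty}=c$ whenever $b_\infty$ is finite.

For a given model, let $\rho=\rho(t)$ be a positive solution to
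\begin{equation}\label{eq:rho}
\frac{\rho'}\rho=\frac1{r_b\sqrt{W_b}}\,,\qquad\hbox{so that}\qquad \frac{\rho^2}{r_b^2}\,g_b=d\rho^2+\rho^2g_{\Sph^m}\,.
\end{equation}
The function $\rho(f)$ plays the part of the pseudo-radial function of~\cite{ABM}. By Lemma~\ref{le:levels} applied to the model, $r_b^2/t$ has a positive limit. Hence $\log\rho$ is asymptotic to a positive multiple of $\sqrt t$ if $\ep=0$, and of $\log t$ if $\ep=1$.

\begin{proposition}\label{pro:agree}
Suppose that $b=b_\infty$ is finite. Then, for large $t_0$, the set $\{f>t_0\}$ can be identified with $(t_0,+\infty)\times\Sph^m$ in such a way that $f=t$,
$$
g=\frac{dt^2}{W}+r_b(t)^2\,h_t\,,
$$
and $W_b/W-1$ and $h_t-g_{\Sph^m}$ are $O(\rho^{-N})$ for every $N$, together with all their derivatives in $t$ and along $\Sph^m$.
\end{proposition}

\begin{proof}
We work in the coordinates~\eqref{eq:flow} and use the following standard fact~\cite[Appendix~A]{BreBook}. If $h_t$ is a family of metrics on a closed manifold and $\sup|\na_{h_t}^k\pa_th_t|_{h_t}$ is integrable in $t$ for every $k$, then $h_t$ converges smoothly to a metric. The $C^k$ norms defined by the $h_t$'s are then uniformly equivalent, and the rate of convergence is found by integrating from $t$ to $+\infty$.

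{\em Steady case.} Compare~\eqref{eq:flow} with the same formula on the model. By Lemmas~\ref{le:weyl} and~\ref{le:binf}, the tensor $\pa_t\gamma_t-2(r_b'/r_b)\gamma_t$ is negligible. Since $\nu$ and $Y$ have bounded derivatives, its iterated derivatives along $\Sigma_t$ and in $t$ also decay exponentially. Passing to $h_t=\gamma_t/r_b^2$ only costs powers of $t$. Hence $h_t$ converges exponentially fast, with all derivatives. By Lemma~\ref{le:levels}, the limit is a metric of curvature $1$ on a sphere, and we identify it with $g_{\Sph^m}$. The claim follows, since $e^{-\theta t}=O(\rho^{-N})$ for every $N$.

{\em Expanding case.} For a tensor $S$, write $S=O_\infty(t^{-a})$ if $|\na^kS|=O(t^{-a-k/2})$ for all $k$. We have $\Ric=O_\infty(t^{-1})$, $\nu=O_\infty(1)$ and $t/W-1=O_\infty(t^{-1})$, and the Lie derivative along $tY$ preserves these classes. By~\eqref{eq:sol} and~\eqref{eq:flow},
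\begin{equation}\label{eq:boot}
t^2\,\pa_t\Big(\frac{\gamma_t}t\Big)=\Big(\frac tW-1\Big)\gamma_t+\frac{2t}W\,\Ric_{|\Sigma_t}\,,\qquad W=t-\frac n2-R\,.
\end{equation}
The right hand side of the first equation is $O_\infty(t^{-1})$. Hence $\gamma_t/t$ converges smoothly at rate $1/t$, and by Lemma~\ref{le:levels} we can identify the limit with $4c^2g_{\Sph^m}$. Thus
$$
g=\frac{dt^2}t+4c^2t\,g_{\Sph^m}+O_\infty(t^{-1})\,,
$$
and the classes $O_\infty$ defined by $g$ and by this cone coincide. As $c_b=c$, the same expansion holds for $g_b$.

Suppose now that $g-g_b=O_\infty(t^{-N})$ for some $N\geq1$. Then the Ricci tensors of the two metrics differ by $O_\infty(t^{-N-1})$, and so do $W$ and $W_b$. Consequently, the right hand sides of the first equation in~\eqref{eq:boot} for $g$ and for $g_b$ differ by $O_\infty(t^{-N-1})$. Integrating from $+\infty$, we obtain $g-g_b=O_\infty(t^{-N-1})$. By induction this holds for every $N$, and the claim follows because $\rho$ is bounded by a power of $t$.
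\end{proof}

\section{Gradient estimates}\label{sec:grad}

As in~\cite{ABM}, the difference between $W$ and its model value obeys an elliptic inequality whose zero order term need not have the favourable sign. There the difficulty is overcome with an explicit weight. Our models are not explicit, so we use the classical sweeping method instead, along families of solutions to~\eqref{eq:ODE}.

\begin{lemma}\label{le:sweep}
Let $V_\tau$, $\tau\in[0,1]$, be positive solutions to~\eqref{eq:ODE} on $[\fmin,+\infty)$, jointly continuous in $(\tau,t)$. Suppose that $W<V_\tau(f)$ outside a compact set independent of $\tau$. If $W<V_0(f)$ on $M$, then $W<V_1(f)$ on $M$.
\end{lemma}

\begin{proof}
Otherwise there is a first $\tau$ for which, setting $V=V_\tau$, the function $\varphi=V(f)-W$ is nonnegative and vanishes at some point $p$. There $W=V(f)>0$, so $Y$ is smooth near $p$. By~\eqref{eq:ODE},
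$$
L\big(V(f)\big)=W\,V''+F\,V'=Q(f,V,V')-V''\varphi\,.
$$
Subtracting~\eqref{eq:LW}, we find that near $p$
$$
L\varphi\,\leq\,Q(f,V,V')-Q(f,V-\varphi,V'-Y\varphi)-V''\varphi\,\leq\,C\big(\varphi+|\na\varphi|\big)\,.
$$
By the Strong Maximum Principle, $\varphi$ vanishes near $p$. Its zero set is therefore open and closed, which contradicts the positivity of $\varphi$ near infinity.
\end{proof}

\begin{theorem}[Gradient estimate]\label{thm:grad}
Let $(M,g,f)$ be a soliton with a round end and let $b=\min\{b_\infty,\fmin\}$. Then
$$
W\leq W_b(f)\quad\hbox{on }M\,,\qquad\hbox{and}\qquad\limsup_{t\to+\infty}\frac{|\Sigma_t|}{r_b(t)^m}\leq|\Sph^m|\,.
$$
\end{theorem}

\begin{proof}
For the first inequality, it suffices to show that $W<W_a(f)$ for all $a<b$ close to $b$. Indeed, we can then let $a\to b$ at the points where $f>b$, while $W=0$ where $f=b$.

{\em Steady case.} Fix $a<b$. Since $a<b_\infty$, the difference $W_a(t)-W_{b_\infty}(t)$ is asymptotic to a positive multiple of $t^{-2}$. By Lemma~\ref{le:binf}, $W<W_a(f)$ outside a compact set $K$. On the Bryant soliton $W_0'=2\Ric(\nu,\nu)>0$, so we also have $W<W_{a'}(f)$ outside $K$ for every $a'\leq a$. As $a'\to-\infty$, $W_{a'}(f)$ tends to $1$ uniformly, whereas $\max_KW<1$. Thus $W<W_{a'}(f)$ on $M$ for some $a'<a$. Lemma~\ref{le:sweep}, applied to the models with parameter in $[a',a]$, gives $W<W_a(f)$.

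{\em Expanding case.} To each pair $(z,\kappa)\in(z_*,+\infty)\times[0,+\infty)$, taken as initial datum at $t=\fmin$, Lemma~\ref{le:ODE} associates a positive solution $V_{z,\kappa}$ to~\eqref{eq:ODE} and a number $\Lambda(z,\kappa)$. Call a pair {\em admissible} if $\Lambda(z,\kappa)<\Lambda_M$. By~\eqref{eq:Wexp} and~\eqref{eq:Vexp}, along any compact path of admissible pairs we have $W<V_{z,\kappa}(f)$ outside a fixed compact set. By Lemma~\ref{le:sweep}, the property
\begin{equation}\label{eq:above}
W<V_{z,\kappa}(f)\quad\hbox{on }M
\end{equation}
propagates along such paths. We proceed in three steps.

First, all the pairs $(z,0)$ are admissible, since $\Lambda(z,0)=0$. In particular $W<V_{0,0}(f)$ outside a compact set. As $z$ decreases to $z_*$, the function $V_{z,0}$ increases to $+\infty$ locally uniformly. Hence~\eqref{eq:above} holds for one pair $(z,0)$, and therefore for all of them.

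Next, for $0<a<\fmin$, let $(z_a,\kappa_a)$ be the datum of the model $g_a$, so that $V_{z_a,\kappa_a}=W_a$. By Lemma~\ref{le:bryant}, we have $\fmin z_a>1/2$, and we can fix $a_0<b$ so small that $\fmin\kappa_{a_0}<\Lambda_M$. By Lemma~\ref{le:ODE}-(ii), the pairs $(z_{a_0},\kappa)$ with $0\leq\kappa\leq\kappa_{a_0}$ are admissible. Hence $W<W_{a_0}(f)$.

Finally, $\Lambda(z_a,\kappa_a)=m(m-1)/(4c_a^2)$ is continuous in $a$, is less than $\Lambda_M$ at $a_0$, and differs from $\Lambda_M$ for $a<b_\infty$. So $(z_a,\kappa_a)$ is admissible for all $a\in[a_0,b)$, and $W<W_a(f)$ for these values. We also obtain $c_b\geq c$.

It remains to bound the area. Apply Lemma~\ref{le:levels} to $M$ and to the model, recalling that $c_b\geq c$ if $\ep=1$. The sectional curvatures of $\Sigma_t$ turn out to be at least $(1-o(1))/r_b(t)^2$, and Bishop's inequality gives the result.
\end{proof}

The equality case is rigid.

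\begin{lemma}\label{le:rigid}
If $b=\fmin$ and $W\equiv W_b(f)$, then $(M,g)$ is isometric to the model solution $g_b$.
\end{lemma}

\begin{proof}
There are no critical points in $\{f>b\}$, and there $Z=0$, by~\eqref{eq:LW} and~\eqref{eq:ODE}. Then~\eqref{eq:flow} gives $\gamma_t=r_b(t)^2h$ for a fixed metric $h$. By Lemma~\ref{le:levels}, $h$ is a metric of constant curvature on a sphere. The quantities $R$, $\Ric(\nu,\nu)$ and the principal curvatures of $\Sigma_t$ are determined by $W_b$, so by the Gauss equation this curvature is $1$, as in the model. Thus $\{f>b\}$ is isometric to~\eqref{eq:model}. The set $\{f=b\}$ has empty interior, because $\Delta f=F(b)>0$ on it. As the diameter of $\{b<f<t\}$ tends to zero when $t\to b$, it is a single point. The isometry extends to this point as a distance preserving bijection, which is smooth by the Myers--Steenrod Theorem.
\end{proof}

\section{Proof of Theorem~\ref{thm:C}: a sharp area bound}\label{sec:C}

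We now integrate the gradient estimate, as is done for the length bounds in~\cite[Section~5]{ABM}. Given a model, set $J=r_b^m\sqrt{W_b}$. On the model we have $\Delta f=W_bJ'/J$, that is,
\begin{equation}\label{eq:J}
\frac{J'}J=\frac F{W_b}-1\,.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
The existence of $\fmin$ and $b_\infty$ was established in Section~\ref{sec:end}. Suppose that $\fmin\leq b_\infty$, so that Theorem~\ref{thm:grad} holds with $b=\fmin$. It suffices to prove that $W\equiv W_b(f)$. Indeed, this identity forces $b_\infty\leq b$, by Lemma~\ref{le:binf} if $\ep=0$ and by~\eqref{eq:Wexp} if $\ep=1$. Hence $b_\infty=\fmin$, and Lemma~\ref{le:rigid} applies.

By~\eqref{eq:norm} and~\eqref{eq:J}, on $\{f>b\}$ we have
\begin{equation}\label{eq:div}
{\rm div}\Big(\frac{\na f}{J(f)}\Big)=\frac{F(f)}{J(f)}\Big(1-\frac W{W_b(f)}\Big)\geq0\,.
\end{equation}
The flux of this field through a regular level set is
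$$
\Phi(t)=\frac1{J(t)}\int_{\Sigma_t}\sqrt W\,d\sigma=\frac1{J(t)}\int_{\{f<t\}}\Delta f\,d\mu\,.
$$
By Theorem~\ref{thm:grad}, $\Phi(t)\leq|\Sigma_t|/r_b(t)^m$ and $\limsup_{t\to+\infty}\Phi(t)\leq|\Sph^m|$.

Let now $t\to b$ along regular values. Since $0\leq W\leq W_b(f)$, we have $\Delta f=F(b)+o(1)$ uniformly on $\{f<t\}$. At a minimum point $q$, the Hessian of $f$ is nonnegative and has trace $F(b)>0$. For every $\delta>0$, in normal coordinates near $q$ we have $f-b\leq\frac12(\na^2f(q)+\delta g)(x,x)$. By the arithmetic-geometric mean inequality, the determinant of $\na^2f(q)+\delta g$ is at most $(F(b)/n+\delta)^n$. As $\delta$ is arbitrary, it follows that
$$
\int_{\{f<t\}}\Delta f\,d\mu\,\geq\,(1-o(1))\,F(b)\,\omega_n\Big(\frac{2n(t-b)}{F(b)}\Big)^{n/2},
$$
where $\omega_n$ is the volume of the Euclidean unit ball. On the model the Hessian at the origin is $(F(b)/n)g$, so the two sides are asymptotically equal, and the left hand side is $|\Sph^m|J(t)$. We conclude that $\liminf_{t\to b}\Phi(t)\geq|\Sph^m|$.

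The integral of the nonnegative function~\eqref{eq:div} over $\{f>b\}$ is therefore zero, and $W\equiv W_b(f)$.
\end{proof}

\section{Proof of Theorems~\ref{thm:A} and~\ref{thm:B}: a conformal metric with zero mass}\label{sec:AB}

We use the Positive Mass Theorem in the following form. It is due to Schoen and Yau for $n\leq7$ \cite{SY79,Sch} and to Witten for spin manifolds~\cite{Wit}. For the general case we refer to Schoen and Yau~\cite{SY22}, see also Lohkamp~\cite{Loh}. Orientability is not needed, since one can pass to the double cover.

\begin{theorem}[Positive Mass Theorem]\label{thm:PMT}
A complete asymptotically flat manifold of dimension $n\geq3$, with nonnegative and integrable scalar curvature, has nonnegative ADM mass at each end. If one of these masses is zero, the manifold is isometric to Euclidean space.
\end{theorem}

\subsection{The conformal factor.}
Given a model, let $\rho$ be as in~\eqref{eq:rho} and set $w=\log(\rho/r_b)$. This is a smooth function on $(b,+\infty)$, and $e^{2w}g_b$ is flat.

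\begin{proposition}\label{pro:conf}
On the region $\{f>b\}$ of any soliton satisfying~\eqref{eq:sol} and~\eqref{eq:norm}, the scalar curvature of $\tilde g=e^{2w(f)}g$ is
\begin{equation}\label{eq:Rtilde}
\tilde R=e^{-2w(f)}A(f)\Big(1-\frac W{W_b(f)}\Big)\,,\qquad A:=(1-2mw')F-\frac{\ep n}2\,.
\end{equation}
Moreover, $A>0$ on $(b,+\infty)$.
\end{proposition}

\begin{proof}
Recall that $e^{2w}\tilde R=R-2m\Delta(w(f))-m(m-1)|\na (w(f))|^2$. By~\eqref{eq:norm}, we have $R=F-W-\ep n/2$ and $\Delta(w(f))=w''W+w'(F-W)$. Hence
$$
e^{2w}\tilde R=A-BW\,,\qquad B:=1-2mw'+2mw''+m(m-1)(w')^2\,.
$$
On the model the left hand side vanishes. Thus $B=A/W_b$, which proves~\eqref{eq:Rtilde}.

We now differentiate $A$, using $F'=\ep$. We eliminate $w''$ by means of $B=A/W_b$, and write $1-2mw'=(A+\ep n/2)/F$. The result is
$$
A'=\Big(1+\frac\ep F-\frac F{W_b}\Big)A+\frac{\ep n(F+\ep)}{2F}+m(m-1)F\,(w')^2\,.
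$$
In view of~\eqref{eq:J}, this can be written as
\begin{equation}\label{eq:A}
\Big(\frac{JA}F\Big)'=\frac JF\,\Big[\frac{\ep n(F+\ep)}{2F}+m(m-1)F\,(w')^2\Big]\,.
\end{equation}
If $s$ denotes the distance from the origin in the model, then
$$
w'=\frac{1-dr_b/ds}{r_b\sqrt{W_b}}\,.
$$
As $s\to0$, the numerator is $O(s^2)$ and the denominator is asymptotic to $F(b)s^2/n$. So $A$ stays bounded and $JA/F\to0$ as $t\to b$. The right hand side of~\eqref{eq:A} is clearly positive if $\ep=1$. It is positive if $\ep=0$ as well, because the positive curvature of the Bryant soliton gives $dr_b/ds<1$. Therefore $A>0$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:A} and~\ref{thm:B}.}
Let $(M,g,f)$ have a round end and set $b=b_\infty$. By Theorem~\ref{thm:C}, we have $b\leq\fmin$. Assume by contradiction that $b<\fmin$. Then $\tilde g=e^{2w(f)}g$ is a smooth metric on the whole of $M$. By Theorem~\ref{thm:grad} and Proposition~\ref{pro:conf}, it satisfies $\tilde R\geq0$. Moreover $\tilde R>0$ at the minimum points of $f$, where $W=0$.

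In the coordinates of Proposition~\ref{pro:agree}, outside the compact set $\{f\leq t_0\}$ we have
$$
\tilde g=\frac{W_b}W\,d\rho^2+\rho^2h_t\,.
$$
Here $\rho\,\pa_\rho=r_b\sqrt{W_b}\,\pa_t$. The function $r_b\sqrt{W_b}$ and its derivatives are bounded by powers of $t$, and $t$ is bounded by a power of $\rho$. Hence, in the Cartesian coordinates $x=\rho\,\omega$, $\omega\in\Sph^m$, Proposition~\ref{pro:agree} gives
$$
\pa^k(\tilde g_{ij}-\delta_{ij})=O(|x|^{-N})\qquad\hbox{for all $k$ and $N$}\,.
$$
So $(M,\tilde g)$ is complete and asymptotically flat, with integrable scalar curvature and zero mass. By Theorem~\ref{thm:PMT} it is flat, against the fact that $\tilde R$ is positive somewhere.

Thus $b_\infty=\fmin$, and by Theorem~\ref{thm:C} the soliton is isometric to $g_{b_\infty}$. If $\ep=0$, this is the Bryant soliton. If $\ep=1$, it is a Bryant expander, and by Definition~\ref{def:exp} its parameter depends only on $n$ and $c$. \qed

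\renewcommand{\theequation}{A-\arabic{equation}}
\renewcommand{\thesection}{A}
\setcounter{equation}{0}
\setcounter{theorem}{0}

\section*{Appendix: expansions of the radial expanders at infinity}

Throughout the appendix $\ep=1$. Consider a soliton of the form $dt^2/V+r^2h$, with $f=t$, where $h$ has constant curvature $k\geq0$. Set
$$
z=\frac{r'}r\,,\qquad\kappa=\frac{m(m-1)k}{r^2}\,,\qquad P(z)=m(m-1)z^2+2mz+1\,.
$$
The normalization~\eqref{eq:norm} gives $R=t-V-n/2$ and $V'/2=t-V-mzV$, and we have $\Ric(\nu,\nu)=(V'-1)/2$. The Gauss equation $\kappa=R-2\Ric(\nu,\nu)+m(m-1)z^2V$ and the tangential part of~\eqref{eq:sol} then yield
\begin{equation}\label{eq:system}
z'=\frac1V\Big(\frac\kappa m+\frac12-tz\Big)\,,\qquad\kappa'=-2z\kappa\,,\qquad\hbox{where}\quad V=\frac{\kappa+t+(m-1)/2}{P(z)}\,.
\end{equation}
Conversely, let $(z,\kappa)$ solve~\eqref{eq:system}, with $P(z)>0$. Differentiating the formula for $V$ gives back $V'/2=t-V-mzV$, and one more differentiation shows that $V$ solves~\eqref{eq:ODE}. We denote by $z_*<0$ the larger root of $P$, so that $P$ is positive and increasing on $(z_*,+\infty)$.

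\begin{lemma}\label{le:ODE}
Given $t_0>0$ and initial data $z(t_0)>z_*$, $\kappa(t_0)\geq0$, the solution to~\eqref{eq:system} exists on $[t_0,+\infty)$ and has $V>0$. Moreover:
\begin{itemize}
\item[(i)] The limit $\Lambda=\lim_{t\to+\infty}t\kappa$ exists, depends continuously on the data, and vanishes only if $\kappa\equiv0$. Locally uniformly in the data,
\begin{equation}\label{eq:Vexp}
V=t-\frac n2-\frac{\Lambda-m(m-1)/4}t+O(t^{-2})\,.
\end{equation}
For $j\geq1$, the $j$-th derivatives of $t\kappa$ and $V/t$ are $O(t^{-j-1})$.
\item[(ii)] If $tz>1/2$ at some time, then from that time on $tz>1/2$ and $t\kappa$ is nonincreasing.
\item[(iii)] If $\kappa\equiv0$, then $V$ increases to $+\infty$, locally uniformly in $t$, as $z(t_0)$ decreases to $z_*$.
\end{itemize}
\end{lemma}

\begin{proof}
The function $1/V$ is smooth across $z=z_*$ and vanishes there. Hence the sets $\{z=z_*\}$ and $\{\kappa=0\}$ are invariant, and the conditions $z>z_*$, $\kappa\geq0$ are preserved. It follows that $\kappa$ grows at most exponentially. Since $z'<0$ when $tz>\kappa/m+1/2$, the solution is global. If $\kappa\equiv0$, the system is a scalar equation with the constant solution $z_*$, and (iii) follows from uniqueness and continuous dependence.

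Set $\eta=tz-1/2$ and $\lambda=t\kappa$. Then
\begin{equation}\label{eq:eta}
\eta'=\frac{\eta+1/2}t+\frac tV\Big(\frac\kappa m-\eta\Big)\,,\qquad\lambda'=-\frac{2\eta\lambda}t\,.
\end{equation}
In particular $\eta'>0$ whenever $\eta=0$, which proves (ii).

We claim that $\eta$ eventually becomes positive. As long as $z\leq0$, the function $z$ increases, so $P(z)$ is bounded away from zero and $z'$ is at least a positive multiple of $1/t$. Hence $z$ becomes positive, and then it stays so. From that time on $\kappa$ is bounded and $P\geq1$, so that $t/V\geq a$ for some $a>0$. For $t\geq1/a$ and $\eta\leq0$, formula~\eqref{eq:eta} gives $\eta'\geq1/(2t)$. This proves the claim. If $\eta(t_1)>0$, the same is true for nearby data, so all the bounds below are locally uniform.

For $t\geq t_1$, the function $\lambda$ is bounded, and $\xi=t\eta>0$ solves
$$
\xi'=\frac{2\xi}t+\frac12+\frac tV\Big(\frac\lambda m-\xi\Big)\,.
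$$
The right hand side is negative if $t\geq8/a$ and $\xi>\max\{2\lambda/m,2/a\}$. Thus $\xi$ is bounded. Since $z=1/(2t)+\xi/t^2$, the ratio $t/V$ is a smooth function of $(1/t,\xi,\lambda)$ that equals $1$ at $1/t=0$. Therefore
$$
\xi'=\frac12+\frac\lambda m-\xi+\frac1t\,H\Big(\frac1t,\xi,\lambda\Big)\,,\qquad\lambda'=-\frac{2\xi\lambda}{t^2}\,,
$$
with $H$ smooth. These equations give $\lambda=\Lambda+O(1/t)$ and $\xi=1/2+\Lambda/m+O(1/t)$, where $\Lambda$ is continuous in the data and is positive unless $\kappa\equiv0$. Hence
$$
P(z)=1+\frac mt+\frac{m+2\Lambda+m(m-1)/4}{t^2}+O(t^{-3})\,,
$$
and~\eqref{eq:Vexp} follows. Finally, differentiating the two equations and arguing by induction on $j\geq1$, we find first $\lambda^{(j)}=O(t^{-j-1})$, and then $(\xi^{(j)})'=-(1+O(1/t))\xi^{(j)}+O(t^{-j-1})$. So $\xi^{(j)}=O(t^{-j-1})$, and (i) is proved.
\end{proof}

For every $b>0$, the singular initial value problem at the origin has a smooth rotationally symmetric local solution with $\na^2f(0)=(b/n)g$, which depends continuously on $b$, see~\cite{Bry,Buz} and~\cite[Chapter~1]{Chow}. With the normalization~\eqref{eq:norm} it has $f(0)=b$. Near the origin it solves~\eqref{eq:system}, with $z\to+\infty$ as $t\to b$, and its continuation by Lemma~\ref{le:ODE} is the Bryant expander $g_b$.

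\begin{lemma}\label{le:bryant}
The expander $g_b$ satisfies $tz>1/2$ on $(b,+\infty)$. It is asymptotic to the round cone whose aperture $c_b$ is given by $\Lambda=m(m-1)/(4c_b^2)$, and $c_b$ is continuous in $b$. If $b\leq1/4$, then
$$
t\kappa\,\leq\,2m(m-1)\,b\qquad\hbox{for all }t\geq2b\,.
$$
In particular, $c_b\to+\infty$ as $b\to0$.
\end{lemma}

\begin{proof}
The inequality $tz>1/2$ holds near $t=b$, hence everywhere by Lemma~\ref{le:ODE}-(ii). Since $r_b^2=m(m-1)/\kappa$, the statements on the cone follow from Lemma~\ref{le:ODE}-(i), using $2\sqrt t$ as radial coordinate.

Let now a dot denote the derivative with respect to the distance $s$ from the origin. As $z>0$, we have $\ddot f=V'/2\leq f$, whence $f\leq b\cosh s$. If $b\leq1/4$, this gives $\ddot f\leq f\leq2b\leq1/2$ for $s\leq1$. The radial part of~\eqref{eq:sol} reads $m\,\ddot r_b=(1/2-\ddot f)\,r_b$, so $r_b$ is convex for $s\leq 1$. At $s=1$ we therefore have $r_b\geq1$ and $t\leq2b$, and so $t\kappa\leq2m(m-1)b$. The monotonicity of $t\kappa$ concludes the proof.
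\end{proof}

\end{document}
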